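\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\ee{{\rm e}}
\def\Teq{T_{\rm eq}}
\def\Topt{T_{\rm opt}}
\def\D{{\mathcal D}}
\def\C{{\mathcal C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[The exact price of anarchy at every load]{The exact price of anarchy at every load in a transport problem with queues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A population leaves a common origin at a constant rate and crosses a network of services, each with a travel time and a first-in first-out queue (Vickrey's model). The routes can be imposed by a planner, who minimizes the time at which the last citizen arrives (the \emph{optimum}), or chosen individually (the \emph{equilibrium}). We determine the worst ratio between the two completion times as a function of the load $\rho$, which is the optimal time divided by the duration of the departures. This ratio is $r/\rho$, where $r-\log r=\rho$ if $\rho\le \ee-1$, and $(r-1)/\log r=\rho$ if $\rho\ge \ee-1$. Thus the conjectured bound $\ee/(\ee-1)$ holds precisely up to the load $\ee-1$, and for large loads the worst ratio is $\log\rho+\log\log\rho+o(1)$. The worst networks come from a duality argument, which shows that queues can be made to exchange flow almost reversibly.
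\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Consider citizens who have to reach some services and then wait to be served. Crippa, Jimenez and Pratelli \cite{CJP} compared two ways of organizing such a city: the \emph{optimum}, in which a planner decides for everybody, and the \emph{equilibrium}, in which everybody decides for himself. In their model each citizen uses one service, and the waiting time is a prescribed function of the number of its customers. They showed by examples that the two solutions differ, and proved that the equilibrium is nevertheless a Pareto optimum.

Here we ask how much time the equilibrium can lose when the queues actually build up and empty during the day, and a citizen may have to pass through several services. The standard description of this situation is the fluid queue model of Vickrey \cite{V}. The city is a directed graph. Each arc $e$ is a service which handles $\nu_e$ citizens per unit time, in order of arrival, and is followed by a journey of duration $\tau_e$. A mass $M$ of citizens leaves an origin $s$ at a constant rate $u$, hence during a time $\Theta=M/u$, and has to reach a destination $t$. We call $\Topt$ the least time in which a planner can bring everybody to $t$, and $\Teq$ the time needed when each citizen takes a quickest route, given the queues he will meet.

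The ratio $\Teq/\Topt$ is the \emph{price of anarchy}. It has been conjectured that it never exceeds $\ee/(\ee-1)$, see \cite{CCO} and \cite{OSV}. The natural measure of how overloaded the city is is the \emph{load}
$$
\rho=\frac{\Topt}{\Theta}\ \ge 1\,,
$$
and we let $P(\rho)$ be the supremum of $\Teq/\Topt$ over all instances of load at most $\rho$. Our main result, Theorem \ref{t:main}, computes this function:
\begin{equation}\label{e:P}
P(\rho)=\frac r\rho\,,\qquad\text{where $r\ge1$ solves}\quad
\begin{cases}
r-\log r=\rho & \text{if } 1\le\rho\le \ee-1\,,\\[2pt]
\dfrac{r-1}{\log r}=\rho & \text{if } \rho\ge \ee-1\,.
\end{cases}
\end{equation}
The constant $\ee/(\ee-1)$ is the value of $P$ at the point where the two branches meet. Beyond this point $P$ keeps increasing, and $P(\rho)=\log\rho+\log\log\rho+o(1)$ as $\rho\to\infty$.

In Section \ref{s:prel} we describe the model and explain how to build an equilibrium with prescribed arrival times. In Section \ref{s:comp} we state the theorem, prove the upper bound and treat the first branch. These parts are short and follow known ideas. They rest on the following observation. Call \emph{speed} of a node the derivative of the arrival time at that node with respect to the departure time. A unit of flow which passes from a node of speed $\alpha$ to a node of speed $\beta$ adds at most $\log(\beta/\alpha)$ to the total length of the queues. Along a route these contributions telescope.

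The substance of the paper is that this estimate is sharp on the second branch. For this, almost all the queue created by the citizens has to end up on a few very short paths, those which the planner would use. So queue has to be created in one place and moved to another with almost no loss. The difficulty is that an arc cannot be switched off at will: as long as it has a queue, the flow on it is dictated by the speed of its head. In Section \ref{s:mach} we show that there are nevertheless finite networks, which we call \emph{machines}, performing exchanges of flow in which the logarithms balance exactly. We obtain them by duality. An obstruction would be a system of prices for the flow, and we prove that admissible prices depend only on the current speed of a node, and behave as its logarithm. In Section \ref{s:constr} we combine machines of two different mean speeds to obtain the worst networks. The argument gives no bound on their size.

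As for earlier work, the equilibria of this model were characterized by Koch and Skutella \cite{KS}, who also began the study of their efficiency. Existence is proved in \cite{CCL}, uniqueness of the arrival times in \cite{OSV}, and the long term behaviour is studied in \cite{CCOl} and \cite{OSV}. Bhaskar, Fleischer and Anshelevich \cite{BFA} obtained the bound $\ee/(\ee-1)$ when the planner may first reduce the capacities. Correa, Cristi and Oosterwijk \cite{CCO} obtained it when he may reduce the rate $u$, and found the value $4/3$ for parallel arcs. Our upper bound is their logarithmic estimate, used without any such reduction. They also observed that $\ee/(\ee-1)$ would hold in general if $\Teq$ were nonincreasing in $u$. Networks with this monotonicity are studied in \cite{CDW}, and a counterexample to it is reported in the references of \cite{GRV}. To our knowledge the sharp bound at loads larger than $\ee-1$ was not known. Finally, the duality argument is reminiscent of the classical facts that proper scoring rules are subgradients of convex functions and that the local ones are logarithmic, see \cite{S}. In our case locality has to be proved.

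\section{Notation and preliminary results on flows over time}\label{s:prel}

\subsection{The model}
An \emph{instance} consists of a finite directed graph, two nodes $s$ and $t$, a \emph{transit time} $\tau_e\ge0$ and a \emph{capacity} $\nu_e>0$ for each arc, a rate $u>0$ and a mass $M>0$. Parallel arcs are allowed. As usual we assume that no directed cycle has zero transit time, that $t$ can be reached from $s$, and that the queues are initially empty. The citizens leave $s$ at the times $\theta\in[0,\Theta]$, where $\Theta=M/u$.

If citizens enter the arc $e$ at the rate $f$, the mass $z$ of its queue satisfies $z'=f-\nu_e$ when $z>0$, and $z'=(f-\nu_e)_+$ when $z=0$. A citizen who finds a queue $z$ leaves the arc after a time $z/\nu_e+\tau_e$. Given the routes of all the citizens, $\ell_v(\theta)$ denotes the earliest time at which the node $v$ can be reached when leaving $s$ at time $\theta$.

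\begin{definition}[Equilibrium and optimum]
A choice of routes is an \emph{equilibrium} if, for almost every $\theta$, the citizens leaving at time $\theta$ reach every node $v$ of their route at time $\ell_v(\theta)$. We then set $\Teq=\ell_t(\Theta)$. We denote by $\Topt$ the least time at which all the citizens can be at $t$, when a planner chooses the routes and may also make people wait at the nodes.
\end{definition}

A \emph{static flow} of value $F$ is a family of nonnegative numbers on the arcs which is conserved at all nodes except $s$ and $t$, with net outflow $F$ at $s$. We recall two known results.

\begin{thm}[\cite{KS}, \cite{CCL}, \cite{OSV}]\label{t:eq}
An equilibrium exists, and the functions $\ell_v$ do not depend on its choice. Let $x_e(\theta)$ be the mass of the citizens who leave before $\theta$ and use $e$. Then $\ell_v$ and $x_e$ are absolutely continuous and nondecreasing, and the waiting time on $e=vw$ is $(\ell_w-\ell_v-\tau_e)_+$. For almost every $\theta\in[0,\Theta]$, $x'$ is a static flow of value $u$ and $x_e'\le\nu_e\ell_w'$. Moreover $x'_e=\nu_e\ell'_w$ if $\ell_w-\ell_v>\tau_e$, and $x'_e=0$ if $\ell_w-\ell_v<\tau_e$.
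\end{thm}

\begin{thm}[\cite{FF}, \cite{FT}]\label{t:ff}
There is a static flow $f$, of value $F\le u$, such that $f_e\le\nu_e$ for all $e$ and
$$
M\le F\,\Topt-\sum_e\tau_ef_e\,.
$$
\end{thm}

The latter is the Ford--Fulkerson formula for the maximal flow over time, applied after adding in front of $s$ an arc of capacity $u$ and transit time $0$.

\subsection{Equilibria with prescribed arrival times}
We shall choose the functions $\ell_v$ first and the network afterwards. Fix an integer $n\ge 1$. For $j=1,\dots,n$, the interval of departure times $[j-1,j]$ is called \emph{step $j$}.

\begin{definition}[Scheme]
A \emph{scheme} is a finite acyclic directed graph, containing a node $s$ without incoming arcs, together with the following data. Each node $v$ has \emph{speeds} $v_1,\dots,v_n\ge1$, with $s_j=1$ for all $j$. We let $\ell_v$ be the continuous function with $\ell_v(0)=0$ and slope $v_j$ in step $j$. Each arc $e=vw$ has a transit time $\tau_e\ge 0$ and a capacity $\nu_e>0$, and \emph{carries} an amount $x_{e,j}$ in step $j$. Setting $\Delta_e=\ell_w-\ell_v-\tau_e$, we require that in each step one of the following holds:
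\begin{itemize}
\item[(Q)] $\Delta_e>0$ in the interior of the step, and $x_{e,j}=\nu_ew_j$;
\item[(T)] $\Delta_e\equiv0$ in the step, and $0\le x_{e,j}\le\nu_ew_j$;
\item[(S)] $\Delta_e\le0$ in the step, and $x_{e,j}=0$.
\end{itemize}
The \emph{surplus} of a node $v\ne s$ in a step is what its incoming arcs carry minus what its outgoing arcs carry.
\end{definition}

Notice that in each step the sum of all surpluses equals the amount which leaves $s$.

\begin{lemma}\label{l:real}
Suppose that a scheme has a node $t$ without outgoing arcs such that, in every step, the surplus is $u>0$ at $t$ and $0$ at the other nodes. Suppose also that in every step each node other than $s$ has an incoming arc satisfying {\rm (Q)} or {\rm (T)}. Then the instance with rate $u$ and mass $un$ has an equilibrium with arrival times $\ell_v$. In particular $\Teq=\ell_t(n)$.
\end{lemma}

\begin{proof}
Route the citizens of step $j$ along a path decomposition of $(x_{e,j})_e$. We check, along a topological order, that those leaving at time $\theta$ pass at $v$ at time $\ell_v(\theta)$ and cannot be there earlier. If this holds at $v$, then $e=vw$ is entered at the rate $x_{e,j}/v_j$, and its queue at time $\ell_v(\theta)$ is $\nu_e(\Delta_e(\theta))_+$. Indeed in case (Q) this quantity grows at the rate $\nu_e(w_j-v_j)/v_j=x_{e,j}/v_j-\nu_e$, while in the other cases it vanishes and the entering rate is at most $\nu_e$. Hence one leaves $e$ at time $\max\{\ell_w(\theta),\ell_v(\theta)+\tau_e\}$. This is never less than $\ell_w(\theta)$, with equality in the cases (Q) and (T). The claim follows at $w$.
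\end{proof}

Two types of arcs will be used repeatedly.

\smallskip
\emph{Links.} Let $\tau\ge0$ be the maximum of $\ell_w-\ell_v$. An arc $vw$ with transit time $\tau$ and large capacity can carry any prescribed amounts in the steps in which $\ell_w-\ell_v\equiv\tau$, and nothing in the others. We call it a \emph{link}. A link can be used in step $j$ whenever
\begin{equation}\label{e:link}
w_i\ge v_i\ \text{ for } i<j\,,\qquad w_j=v_j\,,\qquad w_i\le v_i\ \text{ for } i>j\,.
\end{equation}

\emph{Queue arcs.} Suppose that $w_i\ge v_i$ for all $i$, and $w_j>v_j$. The arc $vw$ with transit time $\ell_w(j-1)-\ell_v(j-1)$ and capacity $\nu$ is the \emph{queue arc opened at step $j$}. It carries $\nu w_i$ in each step $i\ge j$ and, unless we say otherwise, nothing before. If $w_i=v_i$ for all $i<j$, its transit time is $0$ and it may carry any amount up to $\nu w_i$ in the steps $i<j$.

\subsection{Removal of the surplus}
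The next lemma allows us to leave small irregular surpluses at the nodes.

\begin{lemma}\label{l:compl}
Let $1<\kappa<\kappa'\le\kappa^2$ and $Y>0$. Consider a scheme with all speeds less than $\kappa$. Suppose that there are constants $\alpha_v\ge0$ such that, in every step, each $v\ne s$ has surplus at least $\alpha_v$, and at most $\sum_v\alpha_v+Y$ leaves $s$. Then, adding nodes and arcs, one obtains a scheme as in Lemma \ref{l:real}, in which $t$ has constant speed $\kappa'$ and
$$
u=\sum_v\alpha_v+\frac{4Y\kappa'}{\kappa'-\kappa}\,.
$$
\end{lemma}

\begin{proof}
Join $s$ to each node $v\neq s$ by an arc with transit time $0$, carrying $v_j$ times its capacity in step $j$. These arcs always satisfy (Q) or (T). We take them so small that together they carry less than $Y$. Add the node $t$ and, if $\alpha_v>0$, a queue arc $vt$ opened at step $1$ with capacity $\alpha_v/\kappa'$. Now $v$ has a surplus $m_{v,j}>0$ in step $j$, and $\sum_{v\neq s} m_{v,j}<2Y$. Define $m_{s,j}>0$ so that the sum, including $v=s$, is exactly $2Y$, and set $\mu=2Y/(\kappa'-\kappa)$.

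For $1\le j\le n$ add a node $c_j$ with speed $\kappa'$ before step $j$, $\kappa$ in step $j$, and $1$ afterwards. Set $c_0=s$ and $c_{n+1}=t$. Join $c_{j-1}$ to $c_j$ by a queue arc of capacity $\mu$ and transit time $0$, which in every step carries $\mu$ times the speed of $c_j$.

For each $j$ and each node $v$ of the given scheme, including $s$, add a node $o_{v,j}$ with speed $\kappa'$ before step $j$, $v_j$ in step $j$, and $1$ afterwards. In step $j$ it receives $m_{v,j}$ from $v$ through a link. It is joined to $c_j$ by a queue arc opened at step $j$ with capacity $m_{v,j}/\kappa$. In the later steps it receives the amount $m_{v,j}/\kappa$, which this arc carries, through a link from $c_{j-1}$. Both links satisfy \eqref{e:link}.

We check the balance at $c_j$. Before step $j$ it receives and sends $\mu\kappa'$. In step $j$ it receives $\mu\kappa+2Y=\mu\kappa'$ and sends the same. After step $j$ it receives $\mu+2Y/\kappa=\mu\kappa'/\kappa$, and from step $j+2$ on it sends the same. In step $j+1$ it sends $\mu\kappa\ge\mu\kappa'/\kappa$, and we supply the difference through a link from $s$.

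It remains to give $o_{v,j}$ an incoming arc satisfying (T) before step $j$. Add a node $t_0$ of constant speed $\kappa'$. It receives $\mu\kappa'$ per step from $s$ through a queue arc and passes it to $t$ through a link. Join $t_0$ to all the $o_{v,j}$ by links which carry nothing. The graph is acyclic, and $t$ receives $\sum_v\alpha_v+2\mu\kappa'$ in each step.
\end{proof}

\section{A sharp comparison between optimum and equilibrium}\label{s:comp}

\subsection{Statement of the result}
Define
$$
R(r)=\begin{cases} r-\log r&\text{if }1\le r\le \ee\,,\\[2pt] \dfrac{r-1}{\log r}&\text{if } r\ge \ee\,.\end{cases}
$$
This is a continuous increasing bijection of $[1,+\infty[$ onto itself, and $r/R(r)$ is increasing too.

\begin{thm}[Exact price of anarchy]\label{t:main}
{\rm (i)} Every instance satisfies
$$
\frac{\Topt}{\Theta}\ \ge\ R\Big(\frac{\Teq}{\Theta}\Big)\,.
$$
{\rm (ii)} For every $r>1$ there is a sequence of acyclic instances with $\Teq/\Theta\to r$ and $\Topt/\Theta\to R(r)$.

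Consequently $P(\rho)=R^{-1}(\rho)/\rho$ for every $\rho\ge1$, which is \eqref{e:P}.
\end{thm}

Let us see how the last assertion follows. By (i), an instance of load $\rho'\le\rho$ has $\Teq/\Topt\le R^{-1}(\rho')/\rho'\le R^{-1}(\rho)/\rho$. Conversely, if $1<r<R^{-1}(\rho)$, the instances in (ii) eventually have load less than $\rho$, so that $P(\rho)\ge r/R(r)$. Notice also that, in view of (i), to prove (ii) it is enough to have $\Teq/\Theta\to r$ and $\limsup\Topt/\Theta\le R(r)$.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{t:main} {\rm (i)}]
Let $r=\Teq/\Theta$. Set $q_e=(\ell_w-\ell_v-\tau_e)_+$ for $e=vw$, and $\Psi=\sum_e\nu_eq_e$, so that $\Psi(0)=0$. We use Theorem \ref{t:eq}, at almost every $\theta$. If $x_e'>0$, then $\ell'_w>0$, and also $\ell_v'>0$, because $v=s$ or some flow enters $v$. In this case
$$
\nu_eq_e'\le x'_e\log(\ell'_w/\ell'_v)\,.
$$
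Indeed, where $q_e>0$ the left hand side equals $x'_e(1-\ell'_v/\ell'_w)$, and where $q_e=0$ we have $\ell_w-\ell_v=\tau_e$, so that both sides vanish almost everywhere. If instead $x_e'=0$, then $q_e'\le0$. Since $x'$ is a static flow of value $u$ and $\ell'_s=1$, summing over the arcs gives $\Psi'\le u\log\ell'_t$. By Jensen's inequality $\Psi(\Theta)\le M\log r$.

Take now $f$ and $F$ as in Theorem \ref{t:ff}. Then
$$
\Psi(\Theta)\ge\sum_{e=vw}f_e\big(\ell_w(\Theta)-\ell_v(\Theta)-\tau_e\big)
=F(\Teq-\Theta)-\sum_e\tau_ef_e\ge F(\Teq-\Theta-\Topt)+M\,,
$$
and therefore
$$
\Teq-\Theta-\Topt\le\frac MF\,(\log r-1)\,.
$$
We have $\Theta\le M/F\le\Topt$. Using the first of these inequalities if $r\le \ee$, and the second if $r\ge \ee$, we get the claim.
\end{proof}

\subsection{Sharpness for small loads}
For $r\le \ee$, part (ii) is given by a version of the example which shows that the ratio $\ee/(\ee-1)$ can be approached, see \cite{K} and \cite{CCO}.

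\begin{example}\label{ex:small}
Let $1=\sigma_0<\sigma_1<\dots<\sigma_k=r\le \ee$. Take a single step, and nodes $s=v^0,v^1,\dots,v^k=t$ of speeds $\sigma_i$. For $0\le i<k$ take a queue arc $v^iv^{i+1}$ of capacity $1/\sigma_{i+1}$, and an unused arc $v^it$ with capacity $1/\sigma_i-1/\sigma_{i+1}$ and transit time $r-\sigma_i$. By Lemma \ref{l:real}, with $u=M=\Theta=1$, we have $\Teq=r$.

The capacities form a static flow $f$ of value $1$, and
$$
c:=\sum_e\tau_ef_e=\sum_{i<k}(r-\sigma_i)\Big(\frac1{\sigma_i}-\frac1{\sigma_{i+1}}\Big)\ \ge\ \int_1^r\frac{r-\sigma}{\sigma^2}\,d\sigma=r-1-\log r\,.
$$
Every path has transit time at most $r-1\le 1+c$. The planner feeds each path, at its rate in $f$, from time $0$ until $1+c$ minus its transit time. No queue forms, and the mass delivered is $(1+c)-c=1$. So $\Topt\le1+c$, which tends to $r-\log r$ as the subdivision is refined.
\end{example}

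The case $r>\ee$ occupies the rest of the paper.

\section{Reversible exchanges between queues}\label{s:mach}

\subsection{Shapes, exchanges and machines}
In this section we fix numbers $1<a<\Lambda$ and an integer $p\ge4$ so large that $2\Lambda+p-2<pa<2+(p-2)\Lambda$. A \emph{shape} is an element of
$$
\D=\Big\{\sigma\in\,]1,\Lambda[^p\ :\ \sum_{j=1}^p\sigma_j=pa\Big\}\,,
$$
and describes one period of a periodic sequence of speeds. The indices $j$ are called \emph{positions}, and the shape $(a,\dots,a)$ is called \emph{steady}. By the choice of $p$, any two entries of a shape can take arbitrary values in $]1,\Lambda[$.

We work with finitely supported functions on $\D\times\{1,\dots,p\}$, with the $\ell^1$ norm, and write $[\sigma,j]$ for the indicator of a point. The function $x([\pi,j]-[\sigma,j])$ represents the transfer of an amount $x$, once per period at position $j$, from a node of shape $\sigma$ to a node of shape $\pi$.

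\begin{definition}[Exchange]
An \emph{elementary exchange} is a function
$$
x\big([\pi,j]-[\sigma,j]\big)+x'\big([\pi',j+1]-[\sigma',j+1]\big)\,,
$$
where $2\le j\le p-2$, $x,x'\ge0$, $\sigma_j\le\pi_j$, $\pi'_{j+1}\le\sigma'_{j+1}$, and
\begin{equation}\label{e:bal}
x\log\frac{\pi_j}{\sigma_j}=x'\log\frac{\sigma'_{j+1}}{\pi'_{j+1}}\,.
\end{equation}
An \emph{exchange} is a finite sum of elementary ones.
\end{definition}

In words, some flow passes to a faster node, and this pays exactly for some flow passing to a slower node in the next step. Nothing is required of the other entries of the four shapes.

\begin{proposition}[Machines]\label{p:mach}
For every exchange $\xi$ and every $\eta>0$ there are integers $N,B\ge1$ and a finite set $\Sigma\subset\D$, containing the shapes which occur in $\xi$, with the following property. To any scheme, and for any starting step, one can add a \emph{machine}, that is, nodes $(\sigma,l)$, with $\sigma\in\Sigma$ and $0\le l\le N+1$, joined by an acyclic family of arcs, such that:
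\begin{itemize}
\item[(i)] Before the starting step all these nodes have the same constant speed, which we may prescribe. In the next $B$ steps (\emph{start-up}) their speeds lie in $[a,\Lambda[$. Then the speeds of $(\sigma,l)$ repeat $\sigma$ periodically (\emph{running}). At the end of any period we may \emph{stop} the machine, and then all its speeds are $1$ from there on.
\item[(ii)] The only other new arcs are queue arcs opened at the starting step, of total capacity at most $\eta$, going from a \emph{feeding node} to the machine. The feeding node can be any node whose speed is $1$ from the starting step on, and not larger than that of the machine before.
\item[(iii)] In a running step at position $j$, the surplus of $(\sigma,l)$ is at least $\xi(\sigma,j)/N$ if $1\le l\le N$. In all other cases the surplus is nonnegative.
\end{itemize}
\end{proposition}

We call the $N$ nodes $(\sigma,1),\dots,(\sigma,N)$ the \emph{terminals} of shape $\sigma$. If $\xi(\sigma,j)<0$ they must receive from outside, in equal parts, the amount $-\xi(\sigma,j)$. If $\xi(\sigma,j)>0$ they make this amount available.

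For $i$ modulo $p$, let $d_i\in\R^p$ have entry $1$ at position $i$, entry $-1$ at position $i+1$, and zeros elsewhere. Let $\C$ be the convex cone generated by the following functions, where all the shapes belong to $\D$ and $h>0$.
\begin{itemize}
\item[(a)] For a closed chain of shapes $\sigma^0,\sigma^1,\dots,\sigma^m=\sigma^0$, the function
$$\sum_{k=1}^{m}\sum_{j=1}^p\sigma^k_j\big([\sigma^k,j]-[\sigma^{k-1},j]\big)\,.$$
\item[(b)] For $\pi=\sigma-hd_i$ and $j\not\equiv i,i+1$ modulo $p$, the function $[\pi,j]-[\sigma,j]$.
\item[(c)] For $\pi=\sigma+hd_i$ with $1\le i\le p-1$, the function
$$\pi_i\big([\pi,i]-[\sigma,i]\big)+\pi_{i+1}\big([\pi,i+1]-[\sigma,i+1]\big)\,.$$
\end{itemize}
These correspond to a chain of arcs with a permanent queue, to a link, and to an arc whose queue forms at position $i$ and empties at position $i+1$. The key fact is the following.

\begin{lemma}\label{l:dual}
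Every exchange belongs to the closure of $\C$.
\end{lemma}

We first deduce the proposition, by unrolling an element of $\C$ into many layers.

\begin{proof}[Proof of Proposition \ref{p:mach}]
Choose a finite positive combination $\Xi$ of the generators with $\|\Xi-\xi\|_1\le\eta/2$, and let $\Sigma$ be the set of the shapes involved in it or in $\xi$. Put $H=p\Lambda$. During the start-up we give $(\sigma,l)$ the speed $a+lH/B$, which is less than $\Lambda$ if $B$ is large with respect to $N$.

For two nodes $v=(\sigma,l)$ and $w=(\pi,l+1)$, the difference $\ell_w-\ell_v$ vanishes before the start, and increases to $H$ during the start-up. At the end of a running step at position $j$ it equals $H+\sum_{i\le j}(\pi_i-\sigma_i)>0$, and after the stop it equals $H$. For each generator in $\Xi$, with coefficient $\nu$, and each $0\le l\le N$, we add the following arcs.

For type (a), we add the arcs from $(\sigma^{k-1},l)$ to $(\sigma^k,l+1)$, with transit time $0$ and capacity $\nu/N$. They carry nothing before the start and satisfy (Q) afterwards.

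For type (b), we add a link from $(\sigma,l)$ to $(\pi,l+1)$, carrying $\nu/N$ in the running steps at position $j$. This is allowed. If $i\ne p$, the maximum of $\ell_w-\ell_v$ is $H$, and if $i=p$ it is $H+h$. In both cases it is attained throughout the running steps at positions other than $i$ and $i+1$.

For type (c), we add an arc from $(\sigma,l)$ to $(\pi,l+1)$ with transit time $H$ and capacity $\nu/N$. It satisfies (Q) in the running steps at positions $i$ and $i+1$, and (S) in all the other steps.

All arcs increase $l$, so there are no cycles. Below, $X$ denotes a constant depending only on the chosen combination and on $\Lambda$. The nodes with $l=N+1$ have nonnegative surplus, and those with $l=0$ have surplus at least $-X/N$. Let $1\le l\le N$. In a running step the surplus of $(\sigma,l)$ is exactly $\Xi(\sigma,j)/N$. During the start-up and after the stop only the arcs of type (a) are used. Since the chains are closed, those entering $(\sigma,l)$ and those leaving it have the same total capacity. So the surplus is at least $-XH/(NB)$ during the start-up, and is $0$ after the stop.

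A queue arc from the feeding node carries at least its capacity in every step after its opening. We thus obtain (iii) by giving it the capacity $X/N$ when $l=0$, and
$$
\frac1N\Big(\sum_j|\Xi(\sigma,j)-\xi(\sigma,j)|+\frac{XH}{B}\Big)
$$
when $1\le l\le N$. The total is at most $\eta/2+X\,\#\Sigma\,(1/N+H/B)$, which is less than $\eta$ if first $N$ and then $B$ are large.
\end{proof}

\subsection{Prices are local and logarithmic}

\begin{proof}[Proof of Lemma \ref{l:dual}]
By the Hahn--Banach theorem, it is enough to take bounded functions $\varphi_1,\dots,\varphi_p$ on $\D$ such that the linear functional $[\sigma,j]\mapsto\varphi_j(\sigma)$ is nonnegative on $\C$, and to show that it is nonnegative on every elementary exchange. Derivatives and null sets refer to the hyperplane containing $\D$, and indices are taken modulo $p$.

\smallskip
\emph{Step 1. A convex potential.} The generators (a) give $\sum_k\langle\varphi(\sigma^{k-1}),\sigma^k-\sigma^{k-1}\rangle\le0$ for all closed chains, that is, $\varphi$ is cyclically monotone. By \cite[Theorem 24.8]{R} there is a convex function $G$ on $\D$ with
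$$
G(\pi)\ge G(\sigma)+\langle\varphi(\sigma),\pi-\sigma\rangle\qquad\text{for all }\sigma,\pi\in\D\,.
$$
It is Lipschitz, and $\partial_{d_j}G=\varphi_j-\varphi_{j+1}$ at its points of differentiability. The generators (b) say that
\begin{equation}\label{e:mono}
\varphi_j\ \text{ is nonincreasing in the direction $d_i$ whenever } j\not\equiv i,i+1\,.
\end{equation}

\smallskip
\emph{Step 2. The map $\varphi$ is continuous wherever $G$ is differentiable.} Let $\sigma$ be such a point and $\delta>0$. Subgradients at points tending to $\sigma$ converge to the gradient at $\sigma$. So, on some neighbourhood of $\sigma$, each difference $\varphi_j-\varphi_k$ oscillates by at most $\delta$. Since $\sum_id_i=0$, any two points $\pi,\pi'$ close enough to $\sigma$ satisfy $\pi'-\pi=\sum_ih_id_i$ with small $h_i\ge0$. Go from $\pi$ to $\pi'$ using one direction at a time. In the direction $d_i$ the function $\varphi_{i+2}$ does not increase, so any $\varphi_j$ increases by at most $\delta$. Hence $\varphi_j(\pi')\le\varphi_j(\pi)+p\delta$, and we can exchange $\pi$ and $\pi'$. This proves the claim. In particular $\varphi$ is continuous almost everywhere, hence measurable.

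\smallskip
\emph{Step 3. Locality.} Consider the distributions $M_{j,i}=\partial_{d_i}\varphi_j$ and $S_k=\sum_iM_{i+k,i}$. The symmetry of the second derivatives of $G$ gives
$$
M_{j,i}-M_{j+1,i}=M_{i,j}-M_{i+1,j}\,.
$$
Taking $j=i+k$ and summing over $i$, we find $S_k-S_{k+1}=S_{-k}-S_{1-k}$. This means that $S_k+S_{1-k}$ does not depend on $k$. On the other hand $\sum_kS_k=0$, because $\sum_id_i=0$. Therefore $S_k+S_{1-k}=0$ for all $k$. If $k\not\equiv0,1$, all the terms of $S_k$ and of $S_{1-k}$ are nonpositive by \eqref{e:mono}, so they all vanish. We have shown that
$$
\partial_{d_i}\varphi_j=0\qquad\text{whenever } j\not\equiv i,i+1\,.
$$
For fixed $j$, these $p-2$ directions span the tangent space of the \emph{fibres} $\{\sigma\in\D:\sigma_j=\text{const}\}$, which are convex. So there are bounded functions $g_j$ on $]1,\Lambda[$ such that $\varphi_j(\sigma)=g_j(\sigma_j)$ almost everywhere. It follows that $G(\sigma)=\sum_jG_j(\sigma_j)$, for suitable primitives $G_j$ of the $g_j$.

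\smallskip
\emph{Step 4. The logarithm.} Let $1\le i\le p-1$ and $h>0$. The generators (c) give
$$
(y+h)\big(g_i(y+h)-g_i(y)\big)\ \ge\ (z-h)\big(g_{i+1}(z)-g_{i+1}(z-h)\big)
$$
for almost all $y\in\,]1,\Lambda-h[$ and $z\in\,]1+h,\Lambda[$. Integrate against $\chi(y)\tilde\chi(z)$, where $\chi,\tilde\chi$ are smooth probability densities with compact support, divide by $h$, and let $h\to0$. We get $\langle yg_i',\chi\rangle\ge\langle zg'_{i+1},\tilde\chi\rangle$. As $\chi$ and $\tilde\chi$ are arbitrary, there is a constant $J_i$ such that
\begin{equation}\label{e:J}
y\,g_i'(y)\ \ge\ J_i\ \ge\ y\,g_{i+1}'(y)
\end{equation}
in the sense of distributions. For $2\le j\le p-1$ the derivative $g_j'$ is then bounded on both sides, so we may take $g_j$ Lipschitz.

\smallskip
\emph{Step 5. Conclusion.} Let $2\le j\le p-1$. We claim that $\varphi_j(\sigma)=g_j(\sigma_j)$ for \emph{every} $\sigma\in\D$. The function $G_j$ is $C^1$ and the other $G_k$ are Lipschitz, so $G$ is differentiable on a dense subset of each fibre $\{\sigma_j=\text{const}\}$. At these points the claim holds by Step 2. Given any $\sigma$, the points $\sigma+\sum_{i\not\equiv j-1,j}h_id_i$ with small $h_i>0$ form an open subset of its fibre, on which $\varphi_j\le\varphi_j(\sigma)$ by \eqref{e:mono}. Hence $g_j(\sigma_j)\le\varphi_j(\sigma)$. Negative $h_i$ give the opposite inequality.

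Finally, by \eqref{e:J} and \eqref{e:bal}, the value of the functional on an elementary exchange is
\begin{multline*}
x\big(g_j(\pi_j)-g_j(\sigma_j)\big)-x'\big(g_{j+1}(\sigma'_{j+1})-g_{j+1}(\pi'_{j+1})\big)\\
\ge J_j\Big(x\log\frac{\pi_j}{\sigma_j}-x'\log\frac{\sigma'_{j+1}}{\pi'_{j+1}}\Big)=0\,.\qedhere
\end{multline*}
\end{proof}

\section{Construction of the worst networks}\label{s:constr}

Throughout this section $r>1$ is fixed, and
$$
A=\frac{r-1}{\log r}\,,\qquad\text{so that }\ 1<A<r\,.
$$

\subsection{Districts}
The building block, which we call a \emph{district}, contains a path of capacity $1$ and negligible transit time. Its queues delay the citizens so much that its last node has speed about $r$. To keep these queues growing it takes only about $A$ per step from the origin. It also borrows about $r-A$ per step from the previous district, and lends the same amount to the next one.

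\begin{proposition}[Districts]\label{p:distr}
There is a constant $C$, depending only on $r$, with the following property. For every $0<\eps<\min\{1,A-1\}$ there is $\gamma\in\,]0,\eps]$ such that, given $r\le\lambda<\lambda'\le r+\gamma$ and an integer $n_1\ge2$, one can find $n_*>n_1$ for which the following holds whenever $n\ge n_*$. To any scheme with $n$ steps, containing a node $z^-$ of constant speed $\lambda$, one can add nodes, and arcs ending at them, so that:
\begin{itemize}
\item[(i)] the new nodes have speeds at most $\lambda'$ and nonnegative surplus;
\item[(ii)] one of them, $z^+$, has constant speed $\lambda'$, and its surplus is at least $A-\eps$ in every step and at least $r$ from step $n_*$ on;
\item[(iii)] the only old nodes from which new arcs start are $s$ and $z^-$. Those from $z^-$ carry nothing before step $n_1$, and at most $r-A+\eps$ per step afterwards. Those from $s$ carry at most $C$ in each step $j\in[n_1,n_*]$, and at most $A+\eps$ in each other step;
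\item[(iv)] the new arcs contain a path from $s$ to $z^+$ with capacities at least $1$ and transit time at most $\lambda'n_*$.
\end{itemize}
\end{proposition}

We postpone the proof and complete that of the main theorem.

\begin{proof}[Proof of Theorem \ref{t:main} {\rm (ii)}]
By Example \ref{ex:small} it is enough to consider $r>\ee$, so that $R(r)=A$. Fix a small $\eps$, the corresponding $\gamma$, an integer $K\ge(r+C)/\eps$, and speeds $r=\lambda^0<\lambda^1<\dots<\lambda^K=r+\gamma$. Start from $s$ and a node $z^0$ of constant speed $r$, joined by a queue arc of capacity $1$ opened at step $1$.

For $k=1,\dots,K$ apply Proposition \ref{p:distr} with $z^-=z^{k-1}$, $\lambda=\lambda^{k-1}$ and $\lambda'=\lambda^k$, and call $z^k$ the node $z^+$. Each time we take $n_1$ larger than the previous $n_*$. The last value of $n_*$, say $\bar n$, does not depend on $n$.

In the resulting scheme all surpluses are nonnegative, and each of $z^1,\dots,z^K$ keeps a surplus of at least $A-\eps$ in every step. The intervals $[n_1,n_*]$ are disjoint. So the amount leaving $s$ in a step is at most
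$$
r+C+K(A+\eps)\le K(A-\eps)+3\eps K\,.
$$
Apply Lemma \ref{l:compl} with $Y=3\eps K$, $\kappa=r+2\eps$ and $\kappa'=\kappa+\sqrt\eps$, taking $\alpha_v=A-\eps$ at $z^1,\dots,z^K$ and $\alpha_v=0$ elsewhere. Then join each $z^k$, $k\geq1$, to $t$ by an unused arc of capacity $1$ and transit time $(\kappa'-\lambda^k)n$, which satisfies (S). By Lemma \ref{l:real} we obtain an acyclic instance with
$$
\Theta=n\,,\qquad \Teq=\kappa'n\,,\qquad u=K\big(A-\eps+12\kappa'\sqrt\eps\,\big)\ge K\,.
$$
It contains $K$ arc-disjoint paths from $s$ to $t$, with capacities at least $1$ and transit times at most
$$
\tau_*=\kappa\bar n+(\kappa'-r)n\,.
$$
The planner feeds each of them at rate $1$, whence $\Topt\le un/K+\tau_*$. Letting first $n\to\infty$ and then $\eps\to0$, we get $\Teq/\Theta\to r$ and $\limsup\Topt/\Theta\le A$.
\end{proof}

\subsection{Construction of a district}
The nodes of the path slow down one after the other, gradually, from the speed $\lambda'$ to the speed $1$. While doing so they need flow at all the intermediate speeds. Slow machines, of mean speed close to $1$, produce it from flow of speed close to $1$ and flow of speed $\lambda$. A slow machine cannot receive the latter through a link from $z^-$, because of \eqref{e:link}. Fast machines, of mean speed $\lambda$, bridge this gap.

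\begin{proof}[Proof of Proposition \ref{p:distr}]
\emph{Step 1. The amounts.} For an integer $q\ge2$ put $h=(\lambda-1)/q$ and $a=1+h/2$, and
$$
\lambda_0=\lambda'\,,\qquad \lambda_i=\lambda-(i-1)h\,,\qquad \delta_i=\lambda_{i-1}-\lambda_i\qquad(1\le i\le q+1)\,.
$$
Thus $\lambda_1=\lambda$, $\lambda_q=1+h$ and $\lambda_{q+1}=1$. For $1\le i\le q$ let
$$
\omega_i=\frac{\log(\lambda/\lambda_i)}{\log(\lambda/a)}\in[0,1[\,,\qquad\text{so that}\qquad \omega_i\log\frac{\lambda_i}{a}=(1-\omega_i)\log\frac{\lambda}{\lambda_i}\,,
$$
and set $x_1=\sum_{i\le q}\omega_i\delta_i$ and $x_2=\sum_{i\le q}(1-\omega_i)\delta_i=\lambda'-\lambda_q-x_1$. As $q\to\infty$,
$$
x_1\ \longrightarrow\ \frac1{\log\lambda}\int_1^\lambda\log\frac\lambda y\,dy=\frac{\lambda-1}{\log\lambda}-1\,.
$$
Hence, if $\gamma$ is small and $q$ is large,
\begin{equation}\label{e:x}
\lambda_q+x_1\le A+\frac\eps2\,,\qquad x_2\le r-A+\eps\,.
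\end{equation}

\smallskip
\emph{Step 2. A slow unit.} We use Section \ref{s:mach} with this $a$, with $\Lambda=\lambda'$, and with a large period $p$. We need the following shapes, besides the steady one, $\bar\sigma$.
\begin{itemize}
\item The \emph{input shape} $\sigma^j$ has entry $\lambda$ at position $j$, and all the other entries equal to $a_-=(pa-\lambda)/(p-1)$.
\item For $1\le i\le q$ and $j\le p-q$, the \emph{output shape} $\pi^{j,i}$ has entry $\lambda_i$ at the positions $j,\dots,j+q$, and all the other entries equal to each other.
\end{itemize}
For large $p$ these ``other entries'' lie in $]1,a[$. Let $I=\{q+1,\dots,p-q-1\}$. By Step 1,
\begin{align*}
\xi=\sum_{j\in I}\sum_{i=1}^q\Big\{&\omega_i\delta_i\big([\pi^{j,i},j]-[\bar\sigma,j]\big)\\
&+(1-\omega_i)\delta_i\big([\pi^{j+1,i},j+1]-[\sigma^{j+1},j+1]\big)\Big\}
\end{align*}
is an exchange. Take a machine for $\xi$ and a small $\eta$. It has speed $\lambda'$ before its start, and we stop it after $m$ periods. So it is \emph{active}, in start-up or running, for $L=B+mp$ steps.

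Add a node $g$ with speed $\lambda'$ before the start, $a$ in the active steps, and $1$ afterwards. Join the feeding node to $g$ by a queue arc of capacity $x_1/a$, opened at the start. In the running steps at positions in $I$, the node $g$ passes the amount $x_1$ to the steady terminals through links; \eqref{e:link} holds because the start-up speeds are at least $a$.

We call \emph{slow unit} the machine together with $g$, after all capacities and amounts have been divided by $m\,\#I$. Choosing $p$ large, $\eta$ small, and then $m$ large, we have
\begin{equation}\label{e:unit}
\frac{L\,(x_1+\lambda'\eta)}{m\,\#I}\le x_1+\frac\eps4\,.
\end{equation}
The left hand side bounds $L$ times the amount which a unit takes from its feeding node in an active step. Summed over all its steps, a unit needs $x_2$ at its input terminals. For each $i\le q$ it makes $\delta_i$ available at output terminals whose current speed is $\lambda_i$.

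\smallskip
\emph{Step 3. The fast machines.} We use Section \ref{s:mach} again, now with mean speed $\lambda$, with $\Lambda=\lambda'$, and with a large period $p'$. Let $\pi$ have entry $a_-$ at the positions $1,\dots,L$, entry $\lambda$ at the positions $L+1,\dots,2L+1$, and all the other entries equal to each other. These are less than $\lambda'$ if $p'$ is large. The transfer of $x_2$ from the steady shape to $\pi$ at position $L+1$ is an elementary exchange, with $x=0$, since the two speeds coincide there.

Take a machine for it, with a start-up of $B'$ steps, and with $\eta'$ so small that $p'\lambda'\eta'\le\eps/4$. Insert $p'$ copies of it, starting at the steps $n_1,\dots,n_1+p'-1$. They have speed $\lambda$ before their start, are fed by $s$, and never stop. Together they take at most $\eps/4$ per step from $s$.

In each step from $n_2:=n_1+B'+L$ on, exactly one copy is running at position $L+1$. Its steady terminals receive $x_2$ from $z^-$ through links, which satisfy \eqref{e:link}. So $x_2$ is available at its terminals of shape $\pi$.

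\smallskip
\emph{Step 4. Insertion of the slow units.} For each $j$ with $n_2\le j\le n$, add a node $b_j$ with speed $\lambda'$ before step $j$ and $1$ from then on, and a slow unit starting at step $j$ and fed by $b_j$. In any step the active units have different ages, and from step $n_3:=n_2+L$ on all $L$ ages are present. So together they need at most $x_2$ per step at their input terminals, and from step $n_3$ on they make $\delta_i$ available at the speed $\lambda_i$, for each $i\le q$.

We supply the input terminals through links from the fast machines. Let us check \eqref{e:link} in step $j$, for a terminal $v$ of shape $\pi$ at position $L+1$ and an input terminal $w$ of current speed $\lambda$. In the $L$ previous steps $v$ has speed $a_-$, and $w$ has speed at least $a_-$. Earlier still, the unit had not started, so $w$ has the largest speed $\lambda'$. In the $L$ following steps $v$ has speed $\lambda$, and $w$ has speed at most $\lambda$. Later the unit has stopped, and $w$ has speed $1$.

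A stopped unit still takes in each step an amount $S$ from its feeding node, namely the total capacity of the arcs leaving that node. An active unit takes at least $S$. We recycle this flow. From step $j+L$ on, all the nodes of the unit started at step $j$ pass their surplus, whose total is $S$, to $b_{j+L}$ through links. Whatever else the nodes $b_j$ need is supplied by links from $s$. Again \eqref{e:link} holds in both cases. The stopped units give back what they take. So the amount which the $b_j$ receive from $s$ in a step equals the amount taken by the active units, and by \eqref{e:unit} it is at most $x_1+\eps/4$.

\smallskip
\emph{Step 5. The path.} For $n_3\le j\le n+1$ add a node $z_j$ with speed $\lambda'$ before step $j$, speed $\lambda_i$ in step $j+i-1$ for $1\le i\le q$, and speed $1$ afterwards. The node $z^+=z_{n+1}$ has constant speed $\lambda'$. Add also a node $z_*$ with speed $\lambda'$ before step $n_3$ and $1$ from then on.

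Join $z_*$ to $z_{n_3}$ by a queue arc opened at step $n_3$, and $z_j$ to $z_{j+1}$ by a queue arc opened at step $j$. All these arcs have capacity $1$ and transit time $0$. Before its opening, such an arc carries $A-\eps$ in the steps preceding $n_3$, and $\lambda'$ in the others. The node $z_*$ is supplied from $s$ by a queue arc of capacity $(A-\eps)/\lambda'<1$ opened at step $1$ and, from step $n_3$ on, by a link of capacity at least $1$ which provides the rest. This gives (ii) and (iv), with $n_*=n_3+q$.

For $j\le n$, the node $z_j$ is balanced except in the steps $j+i-1$ with $1\le i\le q+1$. In such a step it receives $\lambda_i$ and sends $\lambda_{i-1}$, so it needs $\delta_i$. For $i=q+1$ we supply $\delta_{q+1}=h$ through a link from $s$. For $i\le q$ we use links from the output terminals of current speed $\lambda_i$, at which Step 4 made $\delta_i$ available.

Let us check \eqref{e:link} for these links. The terminal has shape $\pi^{k,i}$ and is running at position $k$, where $q+1\le k\le p-q$. In the previous $i-1$ steps its speed is less than $a$, while that of $z_j$ is larger than $\lambda_i$. Earlier still, $z_j$ has the largest speed $\lambda'$. In the following $q$ steps the terminal has speed $\lambda_i$, and $z_j$ has a smaller one. Later $z_j$ has speed $1$.

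\smallskip
\emph{Step 6. Conclusion.} All the needs have been met, so (i) holds. The graph is acyclic, as one sees by listing first the fast machines, then each $b_j$ followed by its unit in order of $j$, and then the path. The node $z^-$ gives at most $x_2$ per step, and nothing before step $n_1$.

Before step $n_1$ the district takes $A-\eps$ per step from $s$. In any step the machines and units take at most $x_1+\eps/2$ from $s$. The path takes at most $\lambda'+h$, and after step $n_*$ it takes exactly $1+h=\lambda_q$. Together with \eqref{e:x}, this gives (iii). None of the choices made before Step 4 depends on $n$, so neither does $n_*$.
\end{proof}

\subsection{Some consequences}

\begin{corollary}
The inequality $\Teq\le\frac{\ee}{\ee-1}\Topt$ holds for all instances of load at most $\rho$ if and only if $\rho\le \ee-1$. Moreover $P(\rho)=\log\rho+\log\log\rho+o(1)$ as $\rho\to\infty$.
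\end{corollary}

\begin{proof}
The function $P$ is strictly increasing, and $R(\ee)=\ee-1$. For $\rho\ge \ee-1$, formula \eqref{e:P} reads $P=\log\rho+\log P+1/\rho$, which gives the expansion.
\end{proof}

For large loads the whole loss can be due to the citizens leaving home too quickly.

\begin{corollary}
Let $\rho\ge \ee-1$. Among instances of load at most $\rho$, the supremum of the factor by which $\Teq$ can be reduced by lowering the rate $u$, keeping the network and the mass fixed, is exactly $P(\rho)$.
\end{corollary}

\begin{proof}
Lowering $u$ cannot decrease $\Topt$, so the factor is at most $P(\rho)$. The construction of this section works for every $r>1$, and gives instances with $\Teq/\Theta\to r$ and load at most $A+o(1)$. Lower their rate to $K$. The departures now last $M/K$ and the optimal time is at most $M/K+\tau_*$, so the new load tends to $1$. By Theorem \ref{t:main} (i), the new equilibrium time is $(1+o(1))M/K=(A+o(1))\Theta$. The factor therefore tends to $r/A$, and we let $r$ increase to $R^{-1}(\rho)\geq\ee$.
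\end{proof}

\begin{rem}
In the networks of this section the loss is not confined to the last citizens. The one who leaves at time $\theta$ arrives at time $\kappa'\theta$ in the equilibrium, and by time $u\theta/K+\tau_*$ under the plan described above. Hence all the citizens, except an arbitrarily small fraction, are late by a factor close to $r/A$ or larger. The same lower bound then holds for the ratio of the mean arrival times. This contrasts with the static model of \cite{CJP}, where, for strictly increasing queue functions, no citizen can gain without another one losing.
\end{rem}

\end{document}
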